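\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}

\title{A symmetry theorem for exceptional domains in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $m\geq 2$. The nonnegative critical points of the energy
\[
u\longmapsto \int \left(|\nabla u|^2+{\bf 1}_{\{u>0\}}\right)dx
\]
are harmonic where they are positive, and their gradient has unit length on the boundary of their support \cite{AC}. In the theory of this free boundary problem, entire solutions play the part of complete embedded minimal hypersurfaces. We use the terminology of Hauswirth, H\'elein and Pacard \cite{HHP}.

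\begin{definition}
A connected open set $\Omega\subset\R^m$ with smooth nonempty boundary is an {\em exceptional domain} if there is a function $u\in C^\infty(\overline\Omega)$, called a {\em roof function}, which is positive and harmonic in $\Omega$, and such that $u=0$ and $|\nabla u|$ is a positive constant on $\partial\Omega$. We set $K:=\R^m\setminus\Omega$ and we extend $u$ by $0$ to $K$.
\end{definition}

The classification of these domains is the problem raised in \cite{HHP}. If $K$ is bounded, it is a ball \cite{Rei,KLT}. In the plane, Traizet \cite{Tra} classified the domains of finite connectivity and the periodic ones with finite connectivity in the quotient. Besides the half plane and the complement of a disk, he found only the double hairpin of \cite{HHP} and the rows of hollow vortices of \cite{BSS}. His proof rests on a correspondence with minimal surfaces, under which the last two examples become the catenoid and Scherk's surfaces. Bi \cite{Bi} has recently shown that these are the only connected properly embedded minimal surfaces of $\R^3$ with density two at infinity, which extends \cite{MW}.

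No such correspondence is available when $m\geq3$, and there are many more examples. Besides products, let us mention the catenoid type domains of Liu, Wang and Wei \cite{LWW}, the periodic domains of Basulto and Kamburov \cite{BK}, and the perturbed cylinders of Fall, Minlend and Weth \cite{FMW}. The domains of \cite{LWW} have been characterized in \cite{Two} as the only nontrivial ones with two ends, in analogy with Schoen's theorem \cite{Sch}.

\begin{definition}
A {\em blow-down} of $u$ is a locally uniform limit of $u(R_j\,\cdot)/R_j$, where $R_j\to\infty$. A {\em wedge} is a function $\alpha\,|x\cdot e|$, where $\alpha>0$ and $|e|=1$.
\end{definition}

The wedge is the counterpart of a cone of density two. It is the blow-down of the double hairpin, of the rows of vortices and of the domains of \cite{LWW}. It is also the main obstacle in the regularity theory of solutions which do not minimize the energy \cite{JK,CFFS,KWe}, since a solution close to a wedge can have arbitrarily complicated topology. We show that this complexity is nevertheless confined to one hyperplane. We write $x=(x',x_m)$ and $\bar x:=(x',-x_m)$.

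\begin{definition}
An exceptional domain is a {\em symmetric bigraph} if, after a rigid motion, $u(\bar x)=u(x)$ in $\R^m$ and $\partial_m u>0$ on $\overline\Omega\cap\{x_m>0\}$.
\end{definition}

In this case each half of $\partial \Omega$ is a smooth graph over an open subset of $\{x_m=0\}$, and $K$ is the region between the two graphs.

\begin{theorem}\label{main}
Let $\Omega\subset\R^m$ be an exceptional domain. Assume that one blow-down of its roof function is a wedge. Then $\Omega$ is a symmetric bigraph, and every blow-down is a wedge whose zero set is parallel to the hyperplane of symmetry.
\end{theorem}

The hypothesis is equivalent to the following one: $K$ has zero density at infinity and $u$ is not $o(|x|)$. Nothing is assumed on the topology, the ends, the curvature, the Morse index or the periodicity of $\Omega$, nor on the rate of convergence to the wedge. For $m\geq3$, we know of no earlier symmetry result near a wedge which is free of such assumptions.

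We draw three consequences in \S\ref{sec:cons}. If $u$ is not $o(|x|)$, the closed convex hull of $K$ is a half space, a slab or $\R^m$, and $\Omega$ is a half space or a symmetric bigraph in the first two cases. If a superlevel set of $u$ is disconnected, $\Omega$ is a symmetric bigraph. In $\R^3$, every exceptional domain of infinite topology is a symmetric bigraph, unless $u=o(|x|)$.

The moving plane method \cite{Ser} does not apply directly, since contact may occur at infinity, where the geometry of $\partial\Omega$ is not controlled. We reflect instead across very large spheres, as in the method of moving spheres \cite{LZ,McC}. This makes the comparison compact and strict. It implies that the defect of symmetry of $u$, however small it is compared with the distance from $u$ to the wedge, solves a linear Neumann problem in the limit. The passage from this linear problem to a decay estimate follows the compactness scheme of Savin \cite{Sav} and De Silva \cite{DS}.

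\section{A comparison principle for the Kelvin transform}

Until the end of \S\ref{sec:local}, the value of $|\nabla u|$ on $\partial\Omega$ is irrelevant, and we freely multiply roof functions by positive constants. Note that a roof function is continuous and subharmonic in $\R^m$. We set
\[
W(x):=|x_m|,\qquad \gamma:=\frac1{4\sqrt m}.
\]

Given $k\geq0$, $z'\in\R^{m-1}$ and $\lambda\in\R$, we put $y:=x-(z',\lambda)$ and
\[
B=B(k,z',\lambda):=\{x\,:\,2y_m>k|y|^2\},\qquad D:=1-2ky_m+k^2|y|^2 .
\]
Thus $B$ is the ball of radius $1/k$ whose lowest point is $(z',\lambda)$, or a half space if $k=0$. We have $D<1$ in $B$ when $k>0$. The inversion in $\partial B$ and the Kelvin transform of a function $v$ are
\begin{equation}\label{kelvin}
x^B:=(z',\lambda)+\frac{(y',\,-y_m+k|y|^2)}{D},\qquad v^B(x):=D^{1-m/2}\,v(x^B).
\end{equation}
These expressions are smooth in $(k,z',\lambda)$, including at $k=0$.

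The next result uses no bound on the geometry of $\partial\Omega$.

\begin{lemma}\label{spheres}
Let $u$ be a roof function, $G\subset\R^m$ an open set, $k>0$ and $B_\lambda:=B(k,z',\lambda)$ for $\lambda\in[\lambda_0,\lambda_1]$. Assume that the centers of these balls are not in $\overline G$, that $G\cap B_{\lambda_1}=\emptyset$, and that $u\geq u^{B_\lambda}$ on $\partial G\cap B_\lambda$ for all $\lambda$. Then $u\geq u^{B_\lambda}$ in $G\cap B_\lambda$ for all $\lambda$.
\end{lemma}

\begin{proof}
We may assume that $|\nabla u|=1$ on $\partial\Omega$, so that $\nu:=\nabla u$ is the inward unit normal. The function equal to $(u^{B_\lambda}-u)^+$ in $B_\lambda$ and to $0$ elsewhere is continuous and compactly supported on $\overline G\times[\lambda_0,\lambda_1]$. Hence its maximum $\mu(\lambda)$ over $\overline G$ is continuous, and $\mu(\lambda_1)=0$. If $\mu\not\equiv0$, there is a convergent sequence of balls $B_i$ in the family for which this maximum $\mu_i$ is positive and tends to $0$.

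The set where $u^{B_i}-u=\mu_i$ in $\overline{G\cap B_i}$ is a compact subset of $G\cap B_i$. Since $u^{B_i}-u$ is subharmonic away from $\partial\Omega$, the strong maximum principle shows that this set contains a point $x_i\in\partial\Omega$. Then $p_i:=x_i^{B_i}$ lies in $\Omega$, $u(p_i)\to0$, and $u^{B_i}$ is smooth near $x_i$. Moreover $u^{B_i}-\mu_i$ touches $u$ from below at $x_i$, while $u(x_i+h)=(h\cdot\nu(x_i))^++o(|h|)$. Therefore
\begin{equation}\label{touch}
\nabla u^{B_i}(x_i)=t_i\,\nu(x_i),\qquad 0\leq t_i\leq1 .
\end{equation}

We may assume that $x_i\to x$ and $p_i\to p$. Both limits lie on $\partial\Omega$. Let $q_i:=D(x_i)^{-1/2}>1$, and let $S_i$ be the linear reflection which reverses the direction of $p_i-x_i$. Differentiating (\ref{kelvin}), we get
\begin{equation}\label{grad}
\nabla u^{B_i}(x_i)=q_i^m\,S_i\nabla u(p_i)+O(u(p_i)).
\end{equation}
Since $\partial \Omega$ is smooth near $p$, we have $|\nabla u(p_i)|=1+O(u(p_i))$. So (\ref{touch}) gives $q_i^m-1=O(u(p_i))$. As $|p_i-x_i|=(q_i-q_i^{-1})/k$, it follows that
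\begin{equation}\label{lower}
u(p_i)\geq c\,|p_i-x_i|>0
\end{equation}
for some $c>0$ independent of $i$. In particular $p=x$ and $q_i\to1$.

Passing to the limit in (\ref{touch}) and (\ref{grad}), we find $S\nu(x)=t\,\nu(x)$, where $S$ is a limit of the $S_i$ and $t\geq0$. Hence $S\nu(x)=\nu(x)$, which means that the direction of $p_i-x_i$ becomes orthogonal to $\nu(x)$. Using a smooth extension of $u|_{\overline\Omega}$ near $x$, we obtain $u(p_i)=u(p_i)-u(x_i)=o(|p_i-x_i|)$. This contradicts (\ref{lower}).
\end{proof}

We shall check the boundary inequality of Lemma~\ref{spheres} with the help of two computations. The first one concerns spheres which are far from $\{x_m=0\}$.

\begin{lemma}\label{wedge}
Let $B=B(k,0,\lambda)$, where $k,\lambda\geq0$ are not both zero. Let $\xi\in\overline B$ with $\xi_m>0$, and assume that $\xi_m=\gamma|\xi'|$ if $k>0$. If $\xi\in B$, then $W-W^B>0$ at $\xi$. If $\xi\in\partial B$, then $W-W^B$ has a positive inward normal derivative at $\xi$.
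\end{lemma}

\begin{proof}
For $k=0$ we have $W-W^B=x_m-|2\lambda-x_m|$, and the result is clear. For $k>0$, put $s:=1-D$ and $Z:=\lambda+1/k$, so that
\[
W^B=(1-s)^{-m/2}\,|x_m-Zs| .
\]
At $\xi$ we have $0\leq s<1$ and $s/k\leq 2(\xi_m-\lambda)-k|\xi'|^2$. In particular $s\leq 2k\xi_m$ and $k|\xi'|^2\leq2\xi_m$. This yields
\[
Z\geq\frac{\xi_m}{2\gamma^2}>\frac m2\,\xi_m,\qquad
s\left(Z+\frac m2\,\xi_m\right)\leq 2\xi_m-k\left(|\xi'|^2-m\,\xi_m^2\right)<2\xi_m .
\]
If $s>0$, these two inequalities give $|\xi_m-Zs|<(1-\frac m2s)\,\xi_m\leq(1-s)^{m/2}\xi_m$. If $s=0$, we have $W-W^B=s\,(Z-\frac m2x_m)+O(s^2)$ near $\xi$, and the first inequality suffices.
\end{proof}

The second one concerns spheres which are close to $\{x_m=0\}$. Observe that, if roof functions $v_j$ converge locally uniformly to $W$, the convergence is smooth on compact subsets of $\{x_m\neq0\}$.

\begin{lemma}\label{expansion}
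Let $v_j$ be roof functions which converge locally uniformly to $W$. Let $B_j=B(k_j,z_j',\lambda_j)$, where $k_j\to0$, $\lambda_j\to0$ and $z'_j\to z'$. If $x_j\to x$ and $x_m>0$, then
\[
v_j(\bar x_j)-v_j^{B_j}(x_j)=2\lambda_j+k_j\left(|x'-z'|^2-(m-1)\,x_m^2\right)+o(|\lambda_j|+k_j).
\]
\end{lemma}

\begin{proof}
By (\ref{kelvin}), the vector $x_j^{B_j}-\bar x_j$ is $O(|\lambda_j|+k_j)$, and its last coordinate is $2\lambda_j+k_j(|x'-z'|^2-x_m^2)+o(k_j)$. Moreover $D^{1-m/2}=1+(m-2)k_jx_m+o(k_j)$ at $x_j$. It remains to use that $v_j(\bar x_j)\to x_m$, and that $\nabla v_j\to-(0,1)$ uniformly near $\bar x$.
\end{proof}

\section{Almost symmetric roof functions}

We denote by $B_R$ the ball of radius $R$ centered at the origin. Given a roof function $u$, we set
\[
M(R):=\max_{\overline B_R}u,\qquad u_R(x):=\frac{u(Rx)}{M(R)} .
\]

\begin{definition}
Let $u_j$ be roof functions with $M_j(1)=1$, and let $\e_j>0$ tend to $0$. The sequence $(u_j,\e_j)$ is {\em tame}, with constant $C_1$, if:
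\begin{itemize}
\item[(T-1)] $(u_j)_{R_j}\to W$ locally uniformly, for every sequence $1\leq R_j\leq\e_j^{-3/2}$;
\item[(T-2)] $|u_j(x)-u_j(\bar x)|\leq C_1\,\e_j\,|x|^{1/4}M_j(|x|)$ whenever $1\leq|x|\leq\e_j^{-3/2}$ and $x_m\geq\frac\gamma2|x|$.
\end{itemize}
\end{definition}

No rate is required in (T-1), and (T-2) says nothing near the free boundary. We measure the defect of symmetry by
\[
\psi_j(x):=\frac{u_j(\bar x)-u_j(x)}{2\e_j}.
\]
Replacing $u_j(x)$ by $u_j(\bar x)$ preserves tameness and changes $\psi_j$ into $-\psi_j$. The main results of this section are the following.

\begin{proposition}\label{affine}
If $(u_j,\e_j)$ is tame, a subsequence of $\psi_j$ converges, locally uniformly in $\{x_m>0\}$, to an affine function of $x'$.
\end{proposition}

\begin{proposition}\label{monotone}
There exists $a>0$, depending only on $m$ and $C_1$, with the following property. If $(u_j,\e_j)$ is tame and $j$ is large, then $u_j(x',t)\geq u_j(x',s)$ whenever $|x'|\leq1$, $s<t<1$ and $s+t\geq2a\e_j$.
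\end{proposition}

Both follow from a maximum principle for $\psi_j$ in regions which contain the free boundary. Given $h>0$ and $p'\in\R^{m-1}$, we define
\[
G(h,p'):=\{x\,:\,x_m<h+\gamma\,|x'-p'|\}.
\]

\begin{lemma}\label{key}
Let $(u_j,\e_j)$ be tame. Let $G=G(h,p')$, $a\in\R$, $\kappa>0$, $z_j'\to z'$ and
\begin{equation}\label{P}
P(x):=a+\frac\kappa2\left(|x'-z'|^2-(m-1)\,x_m^2\right).
\end{equation}
Assume that $\limsup_j\max_\Sigma(\psi_j-P)<0$ for every compact set $\Sigma\subset\partial G$. Then, for $j$ large and for all $\lambda\geq a\e_j$,
\begin{equation}\label{kineq}
u_j\geq u_j^B\quad\mbox{in}\quad G\cap B,\qquad\mbox{where}\quad B=B(\kappa\e_j,z_j',\lambda).
\end{equation}
Moreover, $\limsup_j\psi_j\leq P$ locally uniformly in $G\cap\{x_m>0\}$.
\end{lemma}

\begin{proof}
The last assertion follows from (\ref{kineq}) with $\lambda=a\e_j$ and from Lemma~\ref{expansion}. For $j$ large, the centers of the balls in (\ref{kineq}) are not in $\overline G$, and these balls miss $G$ when $\lambda$ is large. By Lemma~\ref{spheres}, it is enough to prove the inequality on $\partial G\cap B$.

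Suppose that, along a subsequence, there are $\lambda_j\geq a\e_j$ and points $x_j\in\partial G\cap B_j$, where $B_j=B(\kappa\e_j,z'_j,\lambda_j)$, such that
\begin{equation}\label{bad}
u_j(x_j)<u_j^{B_j}(x_j).
\end{equation}
Let $R_j:=\max(1,|x_j|)$. Since $x_j\in\partial G\cap B_j$, we have $\lambda_j\leq R_j$ and $\kappa\e_j|x_j'-z_j'|^2=O(1+|x_j'|)$. Hence $R_j=O(1/\e_j)$, and $v_j:=(u_j)_{R_j}$ converges to $W$ by (T-1). The dilated ball is $\tilde B_j:=B(\kappa\e_jR_j,z'_j/R_j,\lambda_j/R_j)$. Up to a subsequence,
\[
\kappa\e_jR_j\to k\geq0,\qquad \lambda_j/R_j\to\lambda\geq0,\qquad \xi_j:=x_j/R_j\to\xi,\qquad\xi_m>0 ,
\]
and $R_j$ either is bounded or tends to infinity. In the first situation $k=0$. In the second one, $z_j'/R_j\to0$ and $\xi_m=\gamma|\xi'|$. We distinguish three cases.

{\em Case 1: $(k,\lambda)\neq(0,0)$.} Lemma~\ref{wedge} applies to $B=B(k,0,\lambda)$ and $\xi$. If $\xi\in B$, uniform convergence gives $v_j(\xi_j)>v_j^{\tilde B_j}(\xi_j)$ for $j$ large. If $\xi\in\partial B$, the functions $v_j-v_j^{\tilde B_j}$ vanish on $\partial\tilde B_j$ and converge smoothly near $\xi$, so we reach the same conclusion. This contradicts (\ref{bad}).

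{\em Case 2: $k=\lambda=0$ and $R_j$ is bounded.} By Lemma~\ref{expansion} applied to $u_j$,
\[
u_j(x_j)-u_j^{B_j}(x_j)=2(\lambda_j-a\e_j)+2\e_j\,(P-\psi_j)(x_j)+o\big((\lambda_j-a\e_j)+\e_j\big).
\]
By assumption this is positive for $j$ large, which contradicts (\ref{bad}).

{\em Case 3: $k=\lambda=0$ and $R_j\to\infty$.} We can use (T-2) at $x_j$. Together with Lemma~\ref{expansion} applied to $v_j$, it shows that $v_j(\xi_j)-v_j^{\tilde B_j}(\xi_j)$ is at least
\[
\frac{2\lambda_j}{R_j}+\kappa\e_jR_j\left(|\xi'|^2-(m-1)\,\xi_m^2\right)-C_1\e_jR_j^{1/4}+o\left(\frac{|\lambda_j|}{R_j}+\e_jR_j\right).
\]
Since $|\xi'|^2>(m-1)\xi_m^2$ and $\lambda_j\geq a\e_j$, this is again positive for $j$ large.
\end{proof}

Let $G_1:=G(1,0)$. Outside $G_1$ we have $|x|\geq1$ and $x_m\geq\frac\gamma2|x|$. Moreover $M_j(R)\to R$ locally uniformly. Therefore
\begin{equation}\label{outer}
\limsup_j|\psi_j|\leq C_1|x|^{5/4}\qquad\mbox{locally uniformly in }\R^m\setminus G_1 .
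\end{equation}
On $\partial G_1$ we have $(m-1)x_m^2\leq2m+\frac18|x'|^2$. So the hypothesis of Lemma~\ref{key} holds for $G_1$, for any $\kappa>0$ and any $|z'|\leq1$, provided $a\geq a(\kappa)$, where $a(\kappa)>0$ depends only on $\kappa$, $m$ and $C_1$.

\begin{proof}[Proof of Proposition~\ref{monotone}]
Take $a:=a(1)$. Suppose that the inequality fails for $(x_j',s_j,t_j)$ along a subsequence, along which we may assume that $x_j'$ converges. We apply Lemma~\ref{key} with $G=G_1$, $\kappa=1$ and $z'_j=x_j'$. The inversion in the boundary of $B=B(\e_j,x_j',\lambda)$ sends $(x_j',t_j)$ to the point of the same vertical line at height
\[
\lambda-\frac{t_j-\lambda}{1-\e_j(t_j-\lambda)} .
\]
This height equals $t_j$ for $\lambda=t_j$, and it is at most $s_j$ for $\lambda=\frac12(s_j+t_j)$. Hence it equals $s_j$ for some $\lambda\in[a\e_j,t_j)$. For this $\lambda$, the point $(x_j',t_j)$ lies in $G_1\cap B$. Since $D\leq1$ there, (\ref{kineq}) gives $u_j(x_j',t_j)\geq u_j(x_j',s_j)$, a contradiction.
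\end{proof}

\begin{proof}[Proof of Proposition~\ref{affine}]
By Lemma~\ref{key}, applied to $\psi_j$ and to $-\psi_j$, we have $\limsup|\psi_j|\leq a(\kappa)+\frac\kappa2|x'|^2$ locally uniformly in $G_1\cap\{x_m>0\}$, for every $\kappa>0$. On any compact subset of $\{x_m>0\}$, the $\psi_j$ are harmonic for $j$ large. Taking (\ref{outer}) into account, we see that a subsequence converges to a harmonic function $\psi$ in $\{x_m>0\}$, which is bounded on bounded sets and is $o(|x|^2)$ at infinity. We extend $\psi$ as an even function of $x_m$, and we denote by $\psi^*$ its upper semicontinuous envelope in $\R^m$.

Fix $\eta>0$. We claim that no $C^2$ function $\varphi$ touches $\psi^*+\eta|x_m|$ from above at a point $(p',0)$. Assume the contrary. Averaging $\varphi(x)$ and $\varphi(\bar x)$, we may take $\varphi$ even in $x_m$. Let $\varphi_0:=\psi^*(p',0)$ and $b:=\nabla_{x'}\varphi(p',0)$. By Taylor's formula and the growth of $\psi$, there is $\kappa>0$ such that
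\[
\psi(x)\leq\varphi_0+b\cdot(x'-p')+\frac\kappa4\left(|x'-p'|^2+x_m^2\right)-\eta\,x_m
\]
in the whole of $\{x_m>0\}$. Choose $0<h<\eta/(2m\kappa)$ and set
\[
P(x):=\varphi_0-\frac{\eta h}2+b\cdot(x'-p')+\frac\kappa2\left(|x'-p'|^2-(m-1)\,x_m^2\right).
\]
After completing the square, $P$ has the form (\ref{P}). On $\partial G(h,p')$ we have $x_m\geq h$ and $x_m^2\leq2h^2+2\gamma^2|x'-p'|^2$, so that
\[
P-\psi\geq\kappa\left(\frac14-m\gamma^2\right)|x'-p'|^2+\frac{\eta h}2-m\kappa h^2>0 .
\]
Lemma~\ref{key} now gives $\psi\leq P$ in $G(h,p')\cap\{x_m>0\}$. Hence $\varphi_0\leq\varphi_0-\eta h/2$, which is absurd. This proves the claim.

The function $\psi^*+\eta|x_m|$ is harmonic away from $\{x_m=0\}$. By the claim it is subharmonic in $\R^m$ in the viscosity sense, and hence in the sense of distributions. Letting $\eta$ tend to $0$, we get $\Delta\psi\geq0$ in $\R^m$. The same argument applies to $-\psi$. So $\psi$ is harmonic in $\R^m$. Being $o(|x|^2)$, it is affine, and being even, it does not depend on $x_m$.
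\end{proof}

\section{A local symmetry result}\label{sec:local}

We say that $u$ is {\em $\delta$-close to a wedge at scale $R$} if $\big|u_R-|x\cdot e|\big|\leq\delta$ in $B_1$ for some unit vector $e$. We denote by $\mathcal A$ the set of affine functions $\ell$ with $|\nabla\ell|=1$, and by $\sigma_\ell(x):=x-2\ell(x)\nabla\ell$ the reflection across $\{\ell=0\}$. In this section, $C$ denotes constants which depend only on $m$.

\begin{theorem}\label{local}
There exist $\delta_0>0$ and $C_0$, depending only on $m$, such that the following holds. Let $\delta\leq\delta_0$, and let $u$ be a roof function which is $\delta$-close to a wedge at the scales $1,2,4,\ldots,2^I$. Then there is $\ell\in\mathcal A$, which can be chosen independently of $I$, such that $|\ell(0)|\leq C_0\delta$ and such that, for all $i\geq0$ with $2^i\leq\delta_02^I$:
\begin{itemize}
\item[(i)] $\big|u_{2^i}-|x\cdot\nabla\ell|\big|\leq C_0\,(\delta+2^{(i-I)/4})$ in $B_1$;
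\item[(ii)] if $|x|<2^{i-1}$ and $\ell(x)>\lambda\geq C_0\,2^i\,2^{(i-I)/4}$, then $u(x)\geq u(\sigma_{\ell-\lambda}(x))$. The same is true with $-\ell$ in place of $\ell$.
\end{itemize}
\end{theorem}

We first choose a best hyperplane at each scale. Let $e_i$ be the vector given by the hypothesis at scale $2^i$. Comparing two consecutive scales, we get $|M(2^{i+1})/M(2^i)-2|\leq C\delta$ and, for a suitable choice of signs, $|e_{i+1}-e_i|\leq C\delta$. For an affine function $\ell$, we set $\|\ell\|_i:=|\nabla\ell|+2^{-i}|\ell(0)|$, which is nonincreasing in $i$. We also set
\[
T_i:=\{x\,:\,|x|\leq2^{i-1},\ x\cdot e_i\geq2^{i-4}\gamma\}.
\]

Let $\delta$ and $\eta$ be small, and let $\ell,\ell'\in\mathcal A$ be within distance $\eta$ of $x\cdot e_i$ for the norm $\|\cdot\|_i$. Then
\begin{equation}\label{twoplanes}
\left|\frac{u\circ\sigma_\ell-u\circ\sigma_{\ell'}}{M(2^i)}-\frac{2(\ell-\ell')}{2^i}\right|\leq C(\delta+\eta)\,\|\ell-\ell'\|_i\qquad\mbox{on }T_i .
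\end{equation}
To see this, we may take $i=0$. Both reflections send $T_0$ into the convex set $\{|x|\leq\frac34,\ x\cdot e_0\leq-\frac\gamma{32}\}$, where $|\nabla u_1+e_0|\leq C\delta$ by interior estimates. Moreover
\[
-e_0\cdot(\sigma_\ell-\sigma_{\ell'})=2\,(\ell\,\nabla\ell-\ell'\,\nabla\ell')\cdot e_0=2(\ell-\ell')+O(\eta)\,\|\ell-\ell'\|_0 ,
\]
because $\nabla\ell-\nabla\ell'$ is orthogonal to $\nabla\ell+\nabla\ell'$. This proves (\ref{twoplanes}).

We fix $\eta=\eta_0$, depending only on $m$, with the following property. For $\delta\leq\eta_0$, the maximum of $|u\circ\sigma_\ell-u\circ\sigma_{\ell'}|/M(2^i)$, over $T_i$ or over any ball of radius $2^{i-4}$ contained in $T_i$, is comparable to $\|\ell-\ell'\|_i$. This is possible by (\ref{twoplanes}). We then define
\[
E_i:=\min\left\{\frac{\max_{T_i}|u-u\circ\sigma_\ell|}{M(2^i)}\,:\,\ell\in\mathcal A,\ \|\ell-x\cdot e_i\|_i\leq\eta_0\right\},
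\]
and we choose a minimizer $\ell_i$. Testing with $x\cdot e_i$, we get $E_i\leq2\delta$, and then $\|\ell_i-x\cdot e_i\|_i\leq C\delta$. The set $T_i\cap T_{i+1}$ contains the ball of radius $2^{i-4}$ centered at $2^{i-2}e_i$. Therefore
\[
\|\ell_{i+1}-\ell_i\|_i\leq C\,(E_i+E_{i+1}).
\]

Assume now that, for some $\tau>0$,
\begin{equation}\label{growth}
E_n\leq2^{n/4}\tau\qquad\mbox{for}\quad 0\leq n\leq I .
\end{equation}
Summing the previous inequalities, we obtain $\|\ell_n-\ell_0\|_n\leq C\,2^{n/4}\tau$. Hence, as long as $2^{n/4}\tau$ is smaller than a dimensional constant,
\begin{equation}\label{chain}
\|\ell_0-x\cdot e_n\|_n\leq C(\delta+2^{n/4}\tau),\qquad \max_{T_n}|u-u\circ\sigma_{\ell_0}|\leq C\,2^{n/4}\tau\,M(2^n).
\end{equation}

\begin{lemma}\label{tame}
Let $u_j$ be as above, with parameters $\delta_j\to0$ and $I_j$, and assume that (\ref{growth}) holds with $\tau=\tau_j$. Let $i_j\geq0$ be integers such that $\e_j:=2^{i_j/4}\tau_j\to0$ and $2^{I_j-i_j}\geq\e_j^{-2}$. Choose coordinates in which $\ell_0=x_m$, by rotating and by moving the origin to the nearest point of $\{\ell_0=0\}$. Then, for $j$ large, $((u_j)_{2^{i_j}},\e_j)$ is tame, with a constant which depends only on $m$.
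\end{lemma}

\begin{proof}
We take $2^{i_j}$ as the unit of length. The origin has been moved by $o(1)$, which changes $M(R)$ by a factor $1+o(1)$, uniformly for the radii considered below. If $n=i_j+l$ and $1\leq2^l\leq\e_j^{-2}$, then $n\leq I_j$ and $2^{n/4}\tau_j=2^{l/4}\e_j\leq\e_j^{1/2}$. So (\ref{chain}) applies, and $e_n\to(0,1)$ uniformly in $l$.

Given $R_j\leq\e_j^{-3/2}$ and a fixed $L>1$, we use the hypothesis at the scale $2^l\in[LR_j,2LR_j)$. This gives (T-1). If $x$ is as in (T-2), we choose $2^l\in[3|x|,6|x|)$. Then $x\in T_n$ for $j$ large, and $M(2^l)\leq CM(|x|)$. So (T-2) follows from (\ref{chain}).
\end{proof}

We can now prove that the defect of symmetry decays.

\begin{lemma}\label{decay}
If $\delta$ is smaller than a dimensional constant, then $E_n\leq2^{(n-I)/4}$ for $0\leq n\leq I$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $\delta_j\to0$. For each of them, choose the index $n$ which maximizes $2^{-n/4}E_n$, discard the smaller scales, and dilate so that this index becomes $0$. Then (\ref{growth}) holds with $\tau=\e_j:=E_0$, and $2^{-I_j/4}<\e_j\leq2\delta_j$. By Lemma~\ref{tame} with $i_j=0$, the sequence $(u_j,\e_j)$ is tame after normalization, in coordinates where $\ell_0=x_m$. By Proposition~\ref{affine}, we may assume that $\psi_j\to a+b\cdot x'$ locally uniformly in $\{x_m>0\}$.

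Let $\ell\in\mathcal A$ be the positive multiple of $x_m-\e_j(a+b\cdot x')$. We apply (\ref{twoplanes}) to $\ell$ and $\ell_0$, with $\eta=o(1)$. This gives, uniformly on $T_0$,
\[
u_j\circ\sigma_\ell-u_j=(u_j\circ\sigma_\ell-u_j\circ\sigma_{\ell_0})+2\e_j\psi_j=-2\e_j(a+b\cdot x')+2\e_j\psi_j+o(\e_j)=o(\e_j).
\]
Since $\ell$ is a competitor in the definition of $E_0=\e_j$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
We take $\ell:=\ell_0$, whose choice does not involve $I$. By Lemma~\ref{decay}, (\ref{growth}) holds with $\tau=2^{-I/4}$. The bound on $\ell(0)$ has already been obtained, and (i) follows from (\ref{chain}).

Let $a$ be given by Proposition~\ref{monotone} for the constant of Lemma~\ref{tame}, and take $C_0\geq a$. If (ii) failed for arbitrarily small $\delta_0$, we would get counterexamples with $\delta_j\to0$ and $\e_j:=2^{(i_j-I_j)/4}\to0$. By Lemma~\ref{tame}, they would form a tame sequence, and so would their reflections across $\{\ell=0\}$. This contradicts Proposition~\ref{monotone}, used with $t=\ell(x)/2^{i_j}$ and $s=(2\lambda-\ell(x))/2^{i_j}$.
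\end{proof}

To turn weak monotonicity into strict monotonicity, we use the following remark.

\begin{lemma}\label{strict}
Let $O$ be an open set. If $\partial_mu\geq0$ in $\Omega\cap O$ and $\partial_mu\not\equiv0$ in $\Omega$, then $\partial_mu>0$ on $\overline\Omega\cap O$.
\end{lemma}

\begin{proof}
Since $\Omega$ is connected and $\partial_mu$ is harmonic, it is positive in $\Omega\cap O$. Let $\nu$ be the inward unit normal. As $|\nabla u|$ is constant on $\partial\Omega$, we have $D^2u\,\nu=u_{\nu\nu}\,\nu$ there, and hence
\begin{equation}\label{robin}
|\nabla u|\,\partial_\nu(\partial_mu)=u_{\nu\nu}\,\partial_mu\qquad\mbox{on }\partial\Omega .
\end{equation}
By Hopf's lemma, $\partial_mu$ cannot vanish on $\partial\Omega\cap O$.
\end{proof}

\begin{corollary}\label{global}
There is $\delta_1>0$, depending only on $m$, with the following property. If $u$ is $\delta_1$-close to a wedge at all sufficiently large scales, then $\Omega$ is a symmetric bigraph. If moreover a blow-down of $u$ is a wedge, its zero set is parallel to the hyperplane of symmetry.
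\end{corollary}

\begin{proof}
After a dilation, we apply Theorem~\ref{local} and let $I$ tend to infinity. In coordinates where $\ell=x_m$, we get $u(x',t)\geq u(x',s)$ and $u(x',-t)\geq u(x',-s)$ whenever $s<t$ and $s+t>0$. So $u$ is even in $x_m$ and nondecreasing in $|x_m|$. By (i), it does depend on $x_m$ if $\delta_1$ is small, and Lemma~\ref{strict} applies. Finally, if a blow-down is $\alpha|x\cdot e|$, it is even in $x_m$, so $e$ is vertical or horizontal. The second possibility is excluded by (i).
\end{proof}

\section{From one blow-down to all blow-downs}

From now on, we normalize $|\nabla u|=1$ on $\partial\Omega$. To deduce Theorem~\ref{main} from Corollary~\ref{global}, we must show that the slope of the wedge cannot drift to $0$ as the scale increases. This is the purpose of the following result.

\begin{proposition}\label{slope}
Assume that one blow-down of $u$ is a wedge. Then $\liminf M(R)/R>0$ as $R\to\infty$, and all blow-downs of $u$ are wedges.
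\end{proposition}

We begin with some known facts, for which we refer to \cite{We,KWe}. Harnack's inequality and Hopf's barrier give $u\leq C\,{\rm dist}(\cdot,K)$, so that $|\nabla u|\leq C$. Since $\Delta u$ is the area measure of $\partial\Omega$, the area of $\partial\Omega$ in a ball of radius $r$ is at most $Cr^{m-1}$. Hence, for some $L=L(m)$, the pair $(u,{\bf 1}_\Omega)$ belongs to the class $\mathcal S$ of pairs $(U,\chi)$ on $\R^m$ such that:
\begin{itemize}
\item $U\geq0$ is $L$-Lipschitz, and harmonic in $\{U>0\}$;
\item $\chi$ takes values in $\{0,1\}$, it equals $1$ almost everywhere in $\{U>0\}$, and its total variation in any ball of radius $r$ is at most $Lr^{m-1}$;
\item ${\rm div}\left((|\nabla U|^2+\chi)\,{\rm Id}-2\,\nabla U\otimes\nabla U\right)=0$ in the sense of distributions.
\end{itemize}
Any sequence in $\mathcal S$ with $U_j(0)$ bounded has a subsequence converging to an element of $\mathcal S$. Here $U_j$ converges locally uniformly and in $H^1_{loc}$, and $\chi_j$ converges in $L^1_{loc}$. Weiss' function
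\[
\Theta(x_0,r):=\frac1{|B_r|}\left(\int_{B_r(x_0)}(|\nabla U|^2+\chi)-\frac1r\int_{\partial B_r(x_0)}U^2\right)
\]
is nondecreasing in $r$. If it is constant, $U$ is homogeneous of degree one about $x_0$. Consider a limit $(V,\omega)$ of the pairs $(U(x_0+r\,\cdot)/r,\chi(x_0+r\,\cdot))$, either as $r\to\infty$ (a blow-down), or as $r\to0$ with $U(x_0)=0$ (a blow-up). Then $V$ is homogeneous of degree one, and the mean of $\omega$ over any ball centered at $0$ is $\Theta(x_0,\infty)$, respectively $\Theta(x_0,0)$. In particular the density
\[
\Theta(\Omega):=\lim_{R\to\infty}\frac{|\Omega\cap B_R|}{|B_R|}
\]
exists, and $\frac12\leq\Theta(x_0,r)\leq\Theta(\Omega)$ for all $x_0\in\partial\Omega$ and $r>0$.

The next lemma is also essentially known (see \cite{KWe}), and we include its short proof.

\begin{lemma}\label{cones}
Let $(V,\omega)\in\mathcal S$, where $V$ is homogeneous of degree one.
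\begin{itemize}
\item[(i)] If $V$ vanishes on the hyperplane $e^\perp$, then $(V,\omega)$ is one of the pairs $(0,0)$, $((\pm x\cdot e)^+,{\bf 1}_{\{\pm x\cdot e>0\}})$ or $(\alpha|x\cdot e|,1)$ with $\alpha\geq0$.
\item[(ii)] If $\omega\equiv1$, then $V$ is $0$ or a wedge.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Delta V^2=2|\nabla V|^2$, the restriction of $V$ to each of the two hemispheres bounded by $e^\perp$ satisfies $\int|\nabla V|^2=(m-1)\int V^2$. It is therefore a multiple of the first Dirichlet eigenfunction, that is, $V=\alpha_\pm|x\cdot e|$ in $\{\pm x\cdot e>0\}$. The divergence condition then says that $\omega$ is a constant $\omega_\pm$ on each side, and that $\omega_+-\alpha_+^2=\omega_--\alpha_-^2$. This proves (i).

If $\omega\equiv1$ and $V(x_0)=0$, then $\Theta(x_0,0)=\Theta(x_0,\infty)=1$. So $V$ is homogeneous about $x_0$, and hence invariant under translations along $x_0$. The zero set of $V$ is thus a linear subspace. Its codimension is at most one, for otherwise $V$ would be harmonic in $\R^m$, and hence identically zero. We conclude by (i).
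\end{proof}

In particular, one blow-down of $u$ is a wedge if and only if $\Theta(\Omega)=1$ and $u$ is not $o(|x|)$. In this case every blow-down is $0$ or a wedge.

We also need a lower bound for $u$ in the regions where it is monotone. It rests on a theorem of Kamburov and Wang \cite{KWa}. Suppose that $u$ is stable in a ball $O$, which means that
\[
\int_\Omega|\nabla\zeta|^2\geq-\int_{\partial\Omega}u_{\nu\nu}\,\zeta^2\qquad\mbox{for all }\zeta\in C_c^\infty(O).
\]
Their theorem states that $\sup_{B_r(p)}u\geq c\,r$ whenever $p\in\partial\Omega$ and $B_{2r}(p)\subset O$, where $c>0$ depends only on $m$.

\begin{lemma}\label{nondeg}
There is $c_0>0$, depending only on $m$, such that the following holds. Let $x\in\Omega$ and $d:={\rm dist}(x,K)$. If $\partial_mu\geq0$ in $\Omega\cap B_{2d}(x)$ and $\partial_mu\not\equiv0$ in $\Omega$, then $u(x)\geq c_0\,d$.
\end{lemma}

\begin{proof}
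We may take $x=0$ and $d=1$. By Lemma~\ref{strict}, $\partial_mu>0$ on $\overline\Omega\cap B_2$. Multiplying $\Delta\partial_mu=0$ by $\zeta^2/\partial_mu$ and using (\ref{robin}), we see that $u$ is stable in $B_2$.

Suppose that there is a sequence of such functions with $u_j(0)\to0$, and let $(U,\chi)\in\mathcal S$ be a limit. Then $U=0$ and $\chi=1$ in $B_1$. By the theorem just quoted, there is $p\in\partial B_1$ such that $\sup_{B_r(p)}U\geq cr$ for all $r\leq\frac14$. A blow-up $(V,\omega)$ at $p$ therefore has $V\not\equiv0$, while $V=0$ and $\omega=1$ in a half space. This contradicts Lemma~\ref{cones}(i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{slope}]
It suffices to prove the first assertion. Suppose that $\liminf M(R)/R=0$, and choose $0<\alpha\leq c_0/4$ such that $\limsup M(R)/R>\alpha$. By continuity, there are $r_j<R_j$, both tending to infinity, such that
\[
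M(r_j)=\frac\alpha4\,r_j,\qquad M(R_j)=\alpha R_j,\qquad M(R)\geq\frac\alpha4\,R\quad\mbox{on }[r_j,R_j].
\]
All nonzero blow-downs are wedges. Hence there are $\delta_j\to0$ and $L_j\to\infty$ such that $u$ is $\delta_j$-close to a wedge at every scale in $[r_j,L_jR_j]$.

We set $v:=u(r_j\,\cdot)/r_j$ and $S:=R_j/r_j$, and we now denote by $\Omega$ and $K$ the sets associated with $v$. We apply Theorem~\ref{local} to $v$, with $2^I$ comparable to $L_jS$, and we choose coordinates in which $\ell=x_m$. This moves the origin by $o(1)$. By (i),
\begin{equation}\label{twoslopes}
v\to\frac\alpha4\,W\qquad\mbox{and}\qquad \frac{v(S\,\cdot)}S\to\alpha\,W
\end{equation}
locally uniformly as $j\to\infty$. By (ii), there are $\theta_j\to0$ such that $\partial_mv\geq0$ at all points of $\Omega\cap B_{2S}$ where
\[
x_m>\theta_j\,g(x),\qquad g(x):=(1+|x|)^{5/4}S^{-1/4}.
\]

The function $v$ is harmonic in the open set
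\[
Z:=\{x\in B_S\,:\,0<x_m<4\,{\rm dist}(x,K)\}.
\]
Let $x\in\partial Z\cap B_S$. If $x_m\geq4\theta_jg(x)$, then $x_m=4\,{\rm dist}(x,K)$. In the ball $B_{x_m/2}(x)$, the height exceeds $x_m/2$ and $g$ is at most $2g(x)$. So Lemma~\ref{nondeg} applies and gives $v(x)\geq c_0x_m/4\geq\alpha x_m$. Otherwise, we simply use $v\geq0$. In both cases
\[
\alpha x_m-v\leq4\alpha\theta_j\,g\leq8\alpha\theta_j\left(1+S\,|x/S|^{5/4}\right)\qquad\mbox{on }\partial Z\cap B_S .
\]
On $\partial Z\cap\partial B_S$, we have $\alpha x_m-v\leq o(S)$ by (\ref{twoslopes}).

Let $\Phi$ be the harmonic function in $B_1\cap\{x_m>0\}$ with boundary values $|x|^{5/4}$. Since $|x|^{5/4}$ is subharmonic, we have $\Phi\geq|x|^{5/4}$. Since the boundary values are of class $C^{1,1/4}$ near $0$, we also have $\Phi(x)\leq C|x|$. The maximum principle yields
\[
\alpha x_m-v(x)\leq o(1)\,\big(1+S\,\Phi(x/S)\big)\leq o(1)\,(1+C|x|)\qquad\mbox{in }Z .
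\]
By (\ref{twoslopes}), the point $(0,\frac12)$ belongs to $Z$ for $j$ large, and the left hand side at this point tends to $3\alpha/8$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{slope}, all blow-downs of $u$ are wedges. By compactness, $u$ is $\delta_1$-close to a wedge at all large scales, and Corollary~\ref{global} applies.
\end{proof}

\section{A half space type result and other consequences}\label{sec:cons}

Our first application is a counterpart, in any dimension, of the half space and convex hull theorems of Hoffman and Meeks \cite{HM}.

\begin{corollary}
Let $\Omega\subset\R^m$ be an exceptional domain whose roof function is not $o(|x|)$. If $K$ is contained in a half space, then either $\Omega$ is a half space, or $\Omega$ is a symmetric bigraph and the closed convex hull of $K$ is a slab.
\end{corollary}

\begin{proof}
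Assume that $K\subset\{x_m\leq0\}$, and let $(U,\chi)$ be a blow-down with $U\not\equiv0$. Then $U$ is harmonic in $\{x_m>0\}$. Green's formula for $U$ and $x_m$ on the upper hemisphere shows that the integral of $U$ over the equator vanishes. So $U=0$ on $\{x_m=0\}$, and Lemma~\ref{cones}(i) leaves two possibilities.

If $U=x_m^+$, then $\Theta(\Omega)=\frac12$. So $\Theta(x_0,\cdot)$ is constant for $x_0\in\partial\Omega$, and the smooth domain $\Omega$ is a cone with vertex $x_0$, that is, a half space.

If $U=\alpha|x_m|$, Theorem~\ref{main} shows that $\Omega$ is a symmetric bigraph over a horizontal hyperplane. Hence $K$ lies in a horizontal slab. By the same argument, every half space containing $K$ is horizontal, so the closed convex hull of $K$ is a slab.
\end{proof}

The second application involves no assumption on the growth of $u$.

\begin{corollary}
If $\{u>t\}$ is disconnected for some $t>0$, then $\Omega$ is a symmetric bigraph.
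\end{corollary}

\begin{proof}
Place the origin in $K$. Let $w_1$ and $w_2$ be the restrictions of $u-t$ to two components of $\{u>t\}$, extended by $0$. They are Lipschitz and subharmonic. Set $A_i(R):=\int_{B_R}|\nabla w_i|^2|x|^{2-m}$. By the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, $R^{-4}A_1(R)A_2(R)$ is nondecreasing. Since $A_i(R)\leq CR^2$ and $A_i(R)\leq C\sup_{B_{2R}}w_i^2$, there is $c>0$ such that $\sup_{B_R}w_i\geq cR$ for $R$ large and $i=1,2$.

Let $U$ be a blow-down of $u$, along a sequence for which the rescalings of $w_1$ and $w_2$ converge too. Their limits are nonzero. A compact connected subset of $\{U>0\}$ eventually lies in a single component of the rescaled set $\{u>t\}$. Hence $\{U>0\}$ has at least two components. Let $U_1$ and $U_2$ be the restrictions of $U$ to two of them, and choose $s>0$ so that $f:=U_1-sU_2$ has mean zero on the unit sphere. On this sphere $\int|\nabla f|^2=(m-1)\int f^2$, so $f$ is linear. By Lemma~\ref{cones}(i), $U$ is a wedge, and Theorem~\ref{main} applies.
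\end{proof}

Finally, in dimension three, infinite topology forces symmetry.

\begin{corollary}
Let $\Omega\subset\R^3$ be an exceptional domain whose roof function is not $o(|x|)$. If $\partial\Omega$ is not diffeomorphic to the interior of a compact surface, then $\Omega$ is a symmetric bigraph. This is the case if $\partial\Omega$ has infinitely many components, infinitely many ends or infinite genus.
\end{corollary}

\begin{proof}
If $\Theta(\Omega)=1$, Theorem~\ref{main} applies. So we assume that $\Theta(\Omega)<1$, and we show that $|x|$ has no critical point on $\partial\Omega$ outside a compact set. This implies that $\partial\Omega$ is the interior of a compact surface.

Let $x_j\in\partial\Omega$ be such that $|x_j|\to\infty$. Up to a subsequence, $x_j/|x_j|\to p$, and the rescalings of $(u,{\bf 1}_\Omega)$ by $|x_j|$ converge to some $(U,\chi)$. Then $U(p)=0$, and the bounds $\frac12\leq\Theta(x_j,r)\leq\Theta(\Omega)$ pass to the limit. So a blow-up $(V,\omega)$ of $(U,\chi)$ at $p$ has density in $[\frac12,1)$. The function $V$ is homogeneous of degree one and invariant in the direction $p$. As a function of the two remaining variables, it can only be positive in half planes, so it vanishes on a plane containing $p$. By Lemma~\ref{cones}(i), $(V,\omega)=((x\cdot e)^+,{\bf 1}_{\{x\cdot e>0\}})$ for some unit vector $e\perp p$.

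By a diagonal argument, there are radii $\rho_j$ such that $v_j:=u(x_j+\rho_j\,\cdot)/\rho_j$ and ${\bf 1}_{\{v_j>0\}}$ converge to $V$ and $\omega$. Fix $\e>0$. Weiss' function is at least $\frac12$ at free boundary points. At radius $\e/2$, it tends uniformly to $0$ in $B_1\cap\{x\cdot e<-\e\}$. Hence, for $j$ large, this set contains no free boundary point of $v_j$, and $v_j$ vanishes in it. Therefore
\[
(x\cdot e-2\e)^+\leq v_j\leq(x\cdot e+2\e)^+\qquad\mbox{in }B_1 .
\]
For $\e$ small, the improvement of flatness theorem \cite{AC,DS} states that the free boundary of $v_j$ is then, in $B_{1/2}$, a graph over $e^\perp$ of $C^1$ norm $O(\e)$. So the normal to $\partial\Omega$ at $x_j$ tends to $e$, which is orthogonal to $p$. Thus $x_j$ is not a critical point of $|x|$ for $j$ large.
\end{proof}

\section{Open problems}

We have not treated roof functions with sublinear growth, except those which satisfy the scale invariant hypothesis of Corollary~\ref{global}. It would be interesting to know whether, in $\R^3$, the results of \S\ref{sec:cons} on convex hulls have an unconditional version. The closed convex hull of $K$ should then always be a ball, a round cylinder, a slab, a half space or the whole space.

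Theorem~\ref{main} determines the zero set of the blow-downs, and it bounds their slope from below. We have not shown that this slope is unique. Finally, for domains asymptotic to a wedge, the classification problem of \cite{HHP} is now reduced to bigraphs. It remains to understand which subsets of $\R^{m-1}$ can occur as $K\cap\{x_m=0\}$.

\end{document}
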